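\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\TV}{\mathsf{TV}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\sg}{\mathsf g}
\newcommand{\fw}{\mathfrak w}
\newcommand{\fe}{\mathfrak e}
\newcommand{\hZ}{\widehat Z}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Posterior sampling through the critical point]{Posterior Sampling for $\mathbb Z_2$ Synchronization through the Critical Point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

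\begin{abstract}
In $\mathbb Z_2$ synchronization one observes $Y=\frac{\lambda}{\sqrt n}\theta\theta^\top+\sqrt n\,W$, with $\theta$ uniform on $\{-1,1\}^n$ and $W$ a GOE matrix. We prove that one polynomial-time algorithm samples from the posterior at every signal-to-noise ratio. For each $D$, the expected total-variation error is at most $n^{-D}$ and the running time is at most $n^{C(D)}$, uniformly over all $\lambda=\lambda_n>0$. This includes the recovery threshold $\lambda=1$ and every rate of approach to it. For comparison, the sampler of \cite{Li26} needs a fixed $\lambda>1$, has error $o(1)$, and has an exponent that diverges as $\lambda\downarrow1$. The main step is to show that, uniformly through the phase transition, the maximum of the TAP free energy is within $O(\log n)$ of the log-likelihood and can be found to that accuracy in polynomial time. The proof uses no convexity of the TAP free energy and no state evolution.
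\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Recovering a rank-one signal from a noisy matrix is a basic problem of high-dimensional inference. Its simplest discrete instance is $\mathbb Z_2$ synchronization, where one observes
\[
Y=\frac{\lambda}{\sqrt n}\theta\theta^\top+\sqrt n\,W .
\]
The signal $\theta$ is uniform on $\{-1,1\}^n$. The independent GOE matrix $W$ has variance $1/n$ off the diagonal and $2/n$ on it. The model has a continuous phase transition at $\lambda=1$, above which $\theta$ can be weakly recovered \cite{DAM17}. Put $s=\lambda^2$, $J=\lambda Y/\sqrt n$ and $H(x)=\frac12\ip{x}{Jx}$. The posterior is
\begin{equation}\label{eq:post}
\mu_J(x)=\frac{2^{-n}e^{H(x)-ns/4}}{Z},\qquad Z=2^{-n}\sum_{x\in\{-1,1\}^n}e^{H(x)-ns/4}.
\end{equation}
Here $Z$ is the likelihood ratio between the planted law $\P$ and the null law $\P_0$, under which $J=\sqrt s\,W$.

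Li \cite{Li26} recently gave a polynomial-time sampler for $\mu_J$ at each fixed $\lambda>1$. The exponent in its running time is at least of order $1/(\lambda-1)$. That paper leaves open both uniformity as $\lambda\downarrow1$ and polynomially small error. We settle both, and show that the phase transition is no obstruction to sampling.

\begin{thm}\label{thm:main}
For every $D\ge1$ there are a constant $C(D)$ and a randomized algorithm with the following properties, for all sufficiently large $n$ and all $\lambda>0$, where $\lambda$ may depend on $n$. Given $(Y,\lambda)$, the algorithm runs in time $n^{C(D)}$ and returns a configuration whose conditional law $\widehat\mu(\cdot\mid Y)$ satisfies
\[
\E\,\|\widehat\mu(\cdot\mid Y)-\mu_J\|_{\TV}\le n^{-D}.
\]
It also returns a number $\widetilde Z$ with $\P(|\widetilde Z/Z-1|>n^{-D})\le n^{-D}$.
\end{thm}

Neither the exponent nor the lower bound on $n$ depends on $\lambda$. The theorem thus covers $\lambda=1$, the critical window $\lambda=1+O(n^{-1/3})$, and the whole crossover to fixed $\lambda\neq1$. We count arithmetic operations on real numbers, elementary functions, Gaussian and uniform draws, and symmetric eigendecompositions at unit cost. The exponent is large and we do not optimize it. We make no claim about Glauber dynamics.

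The proof rests on a sharp form of the Thouless--Anderson--Palmer (TAP) approximation. For $m\in[-1,1]^n$ put $Q=\|m\|^2/n$ and
\begin{equation}\label{eq:tap}
\Phi(m)=H(m)-\sum_{i=1}^nI(m_i)+\frac{ns}4(Q^2-2Q),\qquad I(u)=\sup_{h\in\mathbb R}\{hu-\log\cosh h\}.
\end{equation}

\begin{thm}\label{thm:tap}
For every $D\ge1$ there is $C(D)$ such that the following holds for all large $n$ and all $0<\lambda\le\log n$. An algorithm with running time $n^{C(D)}$ finds $\widehat m\in[-1,1]^n$ such that, with $\P$-probability at least $1-n^{-D}$,
\[
\log Z-C(D)\log n\le\Phi(\widehat m)\le\max_m\Phi(m)\le\log Z+C(D)\log n .
\]
\end{thm}

\subsection{Proof strategy}

We sample by simulating further observations of $\theta\theta^\top$ until the signal can be read off. The law of these observations is Brownian motion weighted by the likelihood ratio. A branching particle system samples from this law as soon as the likelihood ratio is known up to a polynomial factor (Lemma~\ref{lem:split}). Thus Theorem~\ref{thm:main} reduces to Theorem~\ref{thm:tap}, and polynomial losses cost nothing.

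Write $\eps=s-1$. If $n\eps^3=O(\log n)$, then $\log Z=O(\log n)$ and we may take $\widehat m=0$. For larger $\eps$ we follow a near-maximizer of $\Phi$ while $s$ increases. The natural way to justify this is local strong concavity. The expected curvature, however, is only of order $\eps^2$, and we would need it down to the scale of the random-matrix edge.

We prove a gap in the values of stationary points instead. Call $\Def(m)=\log Z-\Phi(m)$ the \emph{deficit} of $m$. Proposition~\ref{prop:gap} shows that no stationary point of roughly the right norm has deficit between $C\log n$ and $cn\eps^3$. A small increase of $s$ raises the deficit by at most one, and ascent to a stationary point does not raise it. So the deficit can never cross the gap.

The gap has three ingredients. First, Slepian's inequality in exponential form gives $\E_0\max e^{\Phi}\le1$ on every sphere, and it locates the near-maximizers. Second, a Kac--Rice bound shows that the stationary points so located, weighted by $e^\Phi$, have polynomial total mass. Third, conditionally on such a point, the nearby part of $Z/e^{\Phi}$ has a polynomial second moment, and the rest is negligible. Near $s=1$ the leading terms in these computations cancel. One change of variables, $z\mapsto z-\beta\tanh z$, exhibits the cancellations exactly.

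\subsection{Related sampling results}

Montanari and Wu \cite{MW23} sample the posterior in normalized Wasserstein distance for large fixed $\lambda$, using the algorithmic stochastic localization of \cite{EMS22}. The closest work is \cite{Li26}, which relies on the local convexity theory of \cite{CFM23,Cel24}; see also \cite{RS26}, and \cite{PS26} for Glauber dynamics within a phase. We take from \cite{Li26} the point of view that a polynomially accurate TAP approximation can be corrected afterwards.

For fixed $\lambda<1$ the posterior is contiguous to the Sherrington--Kirkpatrick model. Total-variation samplers for that model are given in \cite{LSS26,DHMR26,HLY26}, and a spectral gap in \cite{OAI26a}. Polynomial mixing at its critical point is proved in \cite{OAI26b}, under the null law. We know of no earlier polynomial-time posterior sampler for $\lambda_n\downarrow1$.

Several tools have earlier sources. Sinclair and Jerrum \cite{SJ89} showed that polynomially accurate counts suffice for sampling, and our particle system is of the type studied in \cite{AV94}. Kac--Rice counts of TAP solutions go back to \cite{BM80}. For this model they were used in \cite{FMM21}, and Gaussian comparison was used in \cite{CFM23}. Conditioning on a TAP solution appears in \cite{HMP24}. The conditional second moment follows \cite{Bol19,BY22}, and Lemma~\ref{lem:upper} is a fractional-moment version of an interpolation bound in \cite{EKJ20}.

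\section{Overview of the algorithm}\label{s:alg}

Throughout, $n$ is large and $c,C$ are positive constants independent of $n$ and $\lambda$. We write $\E_0$ for expectation under $\P_0$. Functions act on vectors coordinatewise, and $\overline f=n^{-1}\sum_if_i$.

\subsection{Correction by splitting}

Let $(W_s)$ be a symmetric matrix Brownian motion with $W_s\overset d=\sqrt s\,W$. Put $J_s=s\theta\theta^\top/n+W_s$ under $\P$, and $J_s=W_s$ under $\P_0$. The observation is $J_{\lambda^2}$. The likelihood ratio of the path up to time $s$ is $Z$ evaluated at $(s,J_s)$, so it is a $\P_0$-martingale. The posterior given this path is $\mu_{J_s}$. Given $J_{\lambda^2}$, the earlier path is a Brownian bridge, which the algorithm simulates once. We use the time grid $\lambda^2+n^{-3}\mathbb Z$.

\begin{lem}\label{lem:exact}
For $s\ge(\log n)^2$ there is a polynomial-time estimator $\widehat\theta(J_s)$ with $\P(\widehat\theta\ne\pm\theta)\le n^{-\omega(1)}$.
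\end{lem}
\begin{proof}
Take the signs of the top eigenvector and apply $x\mapsto\operatorname{sign}(Jx)$ $n$ times. With the stated probability, $\|W\|\le3$ and $\theta_i(J\theta)_i\ge s/2$ for all $i$. By the Davis--Kahan bound, the initial signs differ from one of $\pm\theta$, say $\theta$, in $O(n/s)$ places. If $x$ has $k\le n/8$ errors, then $\theta_i(Jx)_i\ge s/4-\sqrt s\,|(W(x-\theta))_i|$. Since $\|W(x-\theta)\|^2\le36k$, the update leaves at most $576k/s\le k/2$ errors.
\end{proof}

Suppose $\lambda<\log n$, and let $s_+$ be the first grid point with $s_+\ge(\log n)^2$. Number the grid points from $\lambda^2$ to $s_+$ by $k=0,\dots,N$. Let $\cF_k$ be generated by the path up to the $k$th point, and let $Z_k$ be the likelihood ratio there. We will use computable $\cF_k$-measurable weights $\hZ_k\ge0$ that stay zero once they vanish. Unless $\hZ_{N-1}=0$, the last weight is
\[
\hZ_N=2^{1-n}e^{H(\widehat\theta)-ns_+/4}=Z_N\,\mu_{J_{s_+}}(\{\pm\widehat\theta\}),\qquad \widehat\theta=\widehat\theta(J_{s_+}).
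\]

\medskip\noindent\textbf{Algorithm 1 (splitting).}
\begin{enumerate}
\item Start $N_0$ particles, each carrying the path up to time $\lambda^2$.
\item For $k=1,\dots,N$, extend each particle by an independent $\P_0$-increment. Replace it by $\lfloor\hZ_k/\hZ_{k-1}+U\rfloor$ copies, with a fresh $U$ uniform on $[0,1]$.
\item Let $X$ be the number of final particles. Return $\widetilde Z=X\hZ_0/N_0$, and the vector $\widehat\theta$ of a uniformly chosen final particle multiplied by a fair sign.
\end{enumerate}
The output is arbitrary if $\hZ_0=0$ or $X=0$.

\begin{lem}\label{lem:split}
Let $K\ge1$ and $0<\alpha<1$. Suppose that $\E_0\hZ_k\le K$ for all $k$, and that the event
\[
\cG=\{Z_k\le K\hZ_k\text{ for all }k<N,\ \widehat\theta=\pm\theta\}
\]
has $\P(\cG^c)\le\alpha^3$. Take $N_0=\lceil3NK^2\alpha^{-4}\rceil$, and abort if more than $N_0(N+1)K^2\alpha^{-2}$ particles are created. Then the expected total-variation error is at most $C\alpha$, and $|\widetilde Z/Z_0-1|\le2\alpha$ with probability at least $1-C\alpha$.
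\end{lem}
\begin{proof}
For $\cF_0$-measurable $\xi\ge0$ we have $\E[\xi/Z_0]=\E_0\xi$. So by Markov's inequality, outside probability $3\alpha$ the initial path satisfies
\[
\P(\cG^c\mid\cF_0)\le\alpha^2,\qquad \sum_{k=0}^N\E_0[\hZ_k\mid\cF_0]\le\frac{(N+1)KZ_0}\alpha,\qquad \hZ_0\le\frac{KZ_0}\alpha .
\]
The first inequality implies $Z_0\le K\hZ_0$. Fix such a path. By induction, the expected sum of a function $f$ over generation $k$ is $N_0\E_0[f\hZ_k\mid\cF_0]/\hZ_0$. In particular, the algorithm aborts with probability at most $\alpha$.

Put $b=N_0Z_0/\hZ_0\ge N_0\alpha/K$. Call a final particle good if its path satisfies the inequalities in $\cG$. For a symmetric set $\cS\subset\{-1,1\}^n$, let $X_\cS$ count the good particles with $\widehat\theta\in\cS$. Then $\E X_\cS=b\,\P(\cG,\theta\in\cS\mid\cF_0)$. The expected number of final particles that are not good is at most $b\alpha^2$.

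A particle in generation $k$ has at most $Z_k/\hZ_k$ final descendants in expectation. Its number $\nu$ of copies satisfies $\E\nu(\nu-1)\le(\hZ_k/\hZ_{k-1})^2$. Also $\E_0[Z_k^2\mid\cF_{k-1}]\le e^{n^{-2}/2}Z_{k-1}^2\le2Z_{k-1}^2$. Hence the expected number of ordered pairs of good particles that separate at step $k$ is at most
\[
\frac{N_0}{\hZ_0}\,\E_0\Big[\frac{Z_k^2}{\hZ_{k-1}};\ Z_{k-1}\le K\hZ_{k-1}\ \Big|\ \cF_0\Big]\le2Kb .
\]
Therefore $\operatorname{Var}(X_\cS/b)\le(1+2NK)/b\le\alpha^3$. Apply Chebyshev's inequality to $\cS$ and to the whole cube. Outside probability $3\alpha$ we get $X_\cS/b\ge\mu_J(\cS)-2\alpha$ and $|X/b-1|\le2\alpha$. Thus the output lies in $\cS$ with probability at least $\mu_J(\cS)-C\alpha$. Both laws are symmetric, so this bounds their distance. Averaging over the initial path finishes the proof.
\end{proof}

\subsection{Tracking the TAP free energy}\label{ss:track}

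We write $m=\tanh z$ and use the notation
\[
v=1-m^2,\qquad\gamma=sQ,\qquad a=s(1-Q),\qquad S=\overline{zm},\qquad \Psi(z)=\nabla\Phi(m)=Jm-am-z .
\]
Call $z$, or $m$, \emph{nearly stationary} if $\|\Psi(z)\|\le n^{-22}$. Let $\Omega=\{\|J\|\le n\}$. From now on $s\le2(\log n)^2$, so $\P(\Omega^c)\le e^{-cn}$.

\begin{lem}\label{lem:ascent}
On $\Omega$, start the iteration $z\leftarrow z+n^{-4}\Psi(z)$ with $\|z\|\le2n^{3/2}$. It preserves this bound, never decreases $\Phi$, and moves $m$ by at most $1/n$ per step. It reaches a nearly stationary point within $n^C$ steps.
\end{lem}
\begin{proof}
The map $h(m)=Jm-am$ is the gradient of $\Phi+\sum_iI(m_i)$. It is $2n$-Lipschitz and vanishes at zero. The new point $z'$ is a convex combination of $z$ and $h(m)$, which gives the two norm bounds. By convexity of $I$, and since $h(m)-z'=(n^4-1)(z'-z)$,
\[
\Phi(m')-\Phi(m)\ge\ip{h(m)-z'}{m'-m}-n\|m'-m\|^2\ge\|m'-m\|^2 .
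\]
So the squared increments of $m$ sum to at most $n^C$. Finally, $\|\Psi(z')\|\le(1-n^{-4})\|\Psi(z)\|+2n\|m'-m\|$. Hence $\|\Psi\|^2$, summed over all iterates, is also at most $n^C$.
\end{proof}

Let $A=A(D)$ be a large constant, and let $s_-$ be the first grid point with $n(s_--1)^3\ge A\log n$.

\medskip\noindent\textbf{Algorithm 2 (tracking).}
\begin{enumerate}
\item At grid points $s<s_-$, set $m_s=0$.
\item At $s_-$, run the ascent of Lemma~\ref{lem:ascent} from the point constructed in Lemma~\ref{lem:init}. Start from $0$ if that point is undefined or lies outside $[-\frac12,\frac12]^n$.
\item At each later grid point, run the ascent from the previous output.
\end{enumerate}
Denote the output at time $s$ by $m_s$. For $k<N$, let $\hZ_k=e^{\Phi(m_s)}$ at the $k$th grid point. Once $\Omega$ fails at a grid point, stop and set all remaining weights to zero.

\begin{prop}\label{prop:track}
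For every $D$ there are $A$ and $C(D)$ such that, with $\P$-probability at least $1-n^{-D}$, $\Omega$ holds and $\Def(m_s)\le C(D)\log n$ at all grid points $0<s\le s_+$.
\end{prop}

The proof is given in Section~\ref{s:complete}, using the estimates of the next section.

\section{Analysis of the TAP free energy}\label{s:analysis}

\subsection{Scalar parameters}

Let $\sg_\gamma$ be the $\mathcal N(0,\gamma)$ density, and let $G\sim\mathcal N(0,1)$. The density $p_\gamma(z)=e^{-\gamma/2}\cosh(z)\sg_\gamma(z)$ is that of $\pm\gamma+\sqrt\gamma\,G$ with a fair sign. Write $\E_\gamma$ for expectation under it, and set
\[
F(\gamma)=\E_\gamma m^2,\qquad\Lambda(\gamma)=\E_\gamma\log\cosh z,\qquad\vartheta(\gamma)=F(\gamma)/\gamma-F'(\gamma).
\]
We use the following standard facts about this channel; see \cite{DAM17,CFM23}. The function $F$ is smooth and strictly concave, $F(\gamma)=\gamma-\gamma^2+O(\gamma^3)$, and $1-F$ decays exponentially. Moreover,
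\[
\E\tanh(\gamma+\sqrt\gamma G)=F,\quad\E_\gamma zm=\gamma,\quad F'=\E_\gamma v^2,\quad\Lambda'=\tfrac12(1+F),\quad1-F<\frac1{1+\gamma}.
\]
Consequently $\vartheta>0$, $\vartheta=\gamma+O(\gamma^2)$ near zero, and $\gamma\vartheta\to1$ at infinity.

For $s>1$ put $\eps=\min\{s-1,1\}$, and let $q$ be the positive solution of $q=F(sq)$. Define
\[
\varphi(Q)=\Lambda(sQ)-sQ/2-sQ^2/4,\qquad\text{so that}\qquad\varphi'(Q)=\tfrac s2\big(F(sQ)-Q\big).
\]
The facts above give $q\asymp\eps$, $q=\eps+O(\eps^2)$, and $\max\varphi=\varphi(q)=\eps^3/12+O(\eps^4)$. They also give $s(1-q)<1$, and $s(1-q)\to0$ as $s\to\infty$. For $q/2\le Q\le\min\{2q,1\}$ and $\gamma=sQ$,
\begin{equation}\label{eq:scalar}
\vartheta(\gamma)\ge c\eps/s,\qquad|Q-F(\gamma)|\ge c\eps|Q-q|.
\end{equation}
The second bound holds because $F(sQ)/Q$ has derivative $-s\vartheta(\gamma)/Q$.

We fix a small absolute constant $\eps_0$. For $\eps\ge\eps_0$ we have $s(1-q)\le1-c$. We then fix a much smaller constant $\eta_0$, on which the constants $c,C$ of Sections \ref{ss:comp}--\ref{ss:gap} do not depend, and put
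\[
\eta=\eta_0s^{-3},\qquad\delta=\eta^4,\qquad r=n\eps^3\eta^{10}.
\]
Unless stated otherwise, $n\eps^3\ge\log n$.

We often need to treat $z$-dependent scalars, such as $\gamma$, as fixed. On $\Omega$, and for $\|z\|\le n^2$ and $Q\ge1/n$, all exponents and statistics below are H\"older continuous with constants $n^C$. We may therefore round a bounded number of scalars to a polynomially fine grid and sum over the grid. This changes each density by at most a factor $2$ and each statistic by at most $n^{-10}$, and it costs a factor $n^C$. We call this \emph{rounding}.

\subsection{Location of the near-maximizers}\label{ss:comp}

Call $m$ \emph{typical} if $q/2\le Q\le2q$ and the following hold with $\gamma=sQ$:
\begin{itemize}
\item each of $\overline{m^2}$, $\overline{v^2}$, $\overline{I(m)}$ is within $\delta\eps^2$ of the corresponding $\E_\gamma$-mean;
\item $|\Phi(m)/n-\varphi(Q)|\le\delta\eps^2$.
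\end{itemize}

\begin{lem}\label{lem:slepian}
\textup{(a)} For all $0<s\le2(\log n)^2$, $\E_0[\mathbf 1_\Omega\max_me^{\Phi(m)}]\le n^C$.

\textup{(b)} $\E_0\big[\mathbf 1_\Omega\sup\{e^{\Phi(m)}:q/2\le Q\le2q,\ m\text{ not typical}\}\big]\le n^Ce^{-r}$.
\end{lem}
\begin{proof}
By rescaling $m$ slightly downward we may round $Q$, so fix it. Let $\xi\sim\mathcal N(0,nsQ^2/2)$ be independent of $J$, and let $h\sim\mathcal N(0,\gamma\Id)$. For two points of norm $\sqrt{nQ}$ with inner product $nR$, the processes $H(m)+\xi$ and $\ip hm$ have covariances
\begin{equation}\label{eq:cov}
ns(R^2+Q^2)/2\ \ge\ nsQR,
\end{equation}
with equality on the diagonal. Write $h_im_i-I(m_i)=\log\cosh h_i-d_i$. Here $d_i$ is the relative entropy between the signs with means $m_i$ and $m_i'=\tanh h_i$, so $d_i\ge(m_i-m_i')^2/2$. Apply Slepian's inequality and integrate out $\xi$. For any subset $\mathcal C$ of the sphere and any $t>-1$, this gives
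\begin{equation}\label{eq:slep}
\E_0\sup_{\mathcal C}e^{(1+t)\Phi}\le e^{-t(1+t)nsQ^2/4-tn\gamma/2}\,\E_{h\sim p_\gamma^{\otimes n}}\exp\Big\{t\sum_i\log\cosh h_i-(1+t)\inf_{\mathcal C}\sum_id_i\Big\}.
\end{equation}
At $t=0$ the right side is at most one, which proves (a).

Under $p_\gamma$, $\log\cosh h_i$ has subexponential norm at most $C\gamma$. So for $|t|\le c/s$, the right side of \eqref{eq:slep} is at most $\exp\{nt\varphi(Q)+Cnt^2\gamma^2\}$. Take $t=\pm c\delta/s^2$. The points with $|\Phi/n-\varphi(Q)|>\delta\eps^2/2$ then contribute at most $2\exp(-cn\delta^2\eps^2/s^2)$.

Now take $t=0$, and let $\mathcal C$ be the set where one of the three averages is off by more than $\delta\eps^2/2$. The variables $m_i'^2$, $1-(1-m_i'^2)^2$ and $I(m_i')$ have subexponential norm at most $Cs\eps$. By Bernstein's inequality, outside probability $C\exp(-cn\delta^2\eps^2/s^2)$ the three averages of $m'$ are within $\delta\eps^2/4$ of their means, and $\overline{h^2}\le Cs^2\eps$. We have $I(m_i)-I(m_i')=d_i+h_i(m_i-m_i')$. So by Cauchy--Schwarz, the three averages of $m$ differ from those of $m'$ by at most $C(\overline d+s(\eps\overline d)^{1/2})$. Hence $\overline d\ge c\delta^2\eps^3/s^2$ on $\mathcal C$. Since $c\delta^2/s^2\ge\eta^{10}$, (b) follows.
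\end{proof}

Define
\[
\kappa=\frac1s-\overline{v^2},\qquad\beta_0=\frac{S-\gamma}{2Q}.
\]
The inequality $\kappa>0$ is Plefka's condition. Let $\cA$ be the set of $z$ with $\|z\|\le n^2$ and
\begin{equation}\label{eq:A}
|Q-q|\le C\delta\eps,\qquad|\kappa-\vartheta(\gamma)|\le C\delta\eps,\qquad\overline{m^4}\le C\eps^2,\qquad|\beta_0|\le C\delta\eps .
\end{equation}
Typical points satisfy the first three bounds, by \eqref{eq:scalar} and the identities $1/s=Q/\gamma$ and $m^4=v^2-1+2m^2$. At a nearly stationary point, $\Phi/n=S/2-\overline{I(m)}-sQ^2/4+O(n^{-22})$. Since $\E_\gamma I(m)=\gamma-\Lambda(\gamma)$, typicality then gives $|S-\gamma|\le5\delta\eps^2$. Thus, on $\Omega$ and for a suitable absolute $C$, the set $\cA$ contains the $n^{-17}$-neighborhood of every typical nearly stationary point. On $\cA$ we have $\kappa\ge c\eps/s$.

For $x\in\{-1,1\}^n$ put
\[
\rho=\rho(x)=\frac{\ip xm}{nQ},\qquad w=\rho^2,\qquad x^\perp=x-\rho m .
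\]
The \emph{band} of $m$ is the set of $x$ with $|w-1|\le\eta$. Let $Z_{\rm in}$ and $Z_{\rm out}$ be the parts of the sum $Z$ over the band and over its complement. Away from the critical point, a second comparison controls $Z_{\rm out}$.

\begin{lem}\label{lem:band}
If $\eps\ge\eps_0$, then $\P(Z_{\rm out}\ge Z/2\text{ for some typical }m)\le n^Ce^{-r}$.
\end{lem}
\begin{proof}
Given $J$, the signal has law $\mu_J$. So it suffices to bound the probability that $\theta$ lies outside the band of some typical $m$. Such a point has $\Phi/n\ge\varphi(q)-Cs\delta$, and its overlap $M=\ip\theta m/n$ satisfies $||M|-q|\ge c\eta$.

Round $Q$ and $M$. Under $\P$, $H(m)$ is $nsM^2/2$ plus the null process. Use \eqref{eq:cov} and the Sudakov--Fernique inequality, and then add the vanishing term $sM(\ip\theta m-nM)$ to the linear process. This bounds the expected maximum of $\Phi/n$ by $f(M)+Cs\delta$, where
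\[
f(M)=\E\log\cosh(sM+\sqrt{sq}\,G)-\frac{sM^2}2+\frac{s(q^2-2q)}4 .
\]
The function $f$ is even and $f(q)=\varphi(q)$. A Gaussian convolution of $\operatorname{sech}^2$ is even and log-concave, so $f'$ is concave on $[0,\infty)$. As $f'(0)=f'(q)=0$, $f$ increases on $[0,q]$ and decreases afterwards. Also $f''(q)=-s(1-s(1-q))\le-c$ and $|f'''|\le s^3$. Therefore $f(M)\le\varphi(q)-c\eta^2$ whenever $||M|-q|\ge c\eta$. Since $s\delta\ll\eta^2$, Gaussian concentration bounds the probability by $n^C\exp(-cn\eta^4/s)$.
\end{proof}

\subsection{Counting nearly stationary points}

Let $\E^z$ denote $\P_0$-expectation conditional on $Jm=z+am$. Under this conditioning, the restriction of $J$ to $m^\perp$ keeps its law, and
\begin{equation}\label{eq:phicond}
\Phi(m)=\sum_i\log\cosh z_i-\frac{nS}2-\frac{n\gamma Q}4 .
\end{equation}
Define
\[
\fw(z)=e^{n\beta_0^2/s}\prod_{i=1}^np_\gamma(z_i),
\]
where $\gamma$ and $\beta_0$ are functions of $z$.

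\begin{lem}\label{lem:KR}
Let $k\in\{0,1,2\}$, and let
\[
f(z)=e^{(1-k)\Phi(m)}\sum_{x^1,\dots,x^k}\chi(z,x^1,\dots,x^k)\,e^{H(x^1)+\dots+H(x^k)}
\]
with deterministic $\chi\ge0$. Let $f_*(z_0)$ be the infimum of $f$ over $\|z-z_0\|\le n^{-17}$. Then
\[
\E_0\big[\mathbf 1_\Omega\sup f_*(z_0)\big]\le n^C\int_{\cA}\fw(z)\,\E^z[e^{-\Phi(m)}f(z)]\,dz,
\]
where the supremum is over typical nearly stationary points.
\end{lem}
\begin{proof}
Let $V=\operatorname{diag}(v)$, and let $T=V^{-1}+a\Id-J-2s\,mm^\top/n$. The Jacobian of $\Psi$ is $-TV$. Put $B(z)=(T+\mathrm i\,\Id/n)V$. On $\Omega$, $B$ is $Cn$-Lipschitz in $z$. Since $T$ is real symmetric, $\|Bu\|\ge\|Vu\|/n$. Together with $\|T-V^{-1}\|\le2n$, this gives $\|B^{-1}\|\le Cn^2$.

Let $\varrho=n^{-20}$, and let $z_0$ be nearly stationary. The ellipsoid
\[
\{z_0+u:\ u\in\mathbb R^n,\ \|B(z_0)u\|\le(1-1/n)\varrho\}
\]
has diameter at most $Cn^{-18}$. By Taylor's formula, $\|\Psi\|\le\varrho$ on it, and $|\det B|$ varies on it by at most a factor $2$. Its volume is $(1-1/n)^n\mathrm{vol}_\varrho/|\det B(z_0)|$, where $\mathrm{vol}_\varrho$ is the volume of the ball of radius $\varrho$. Hence, on $\Omega$,
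\[
\sup f_*(z_0)\le\frac C{\mathrm{vol}_\varrho}\int_\cA f(z)\,|\det B(z)|\,\mathbf 1\{\|\Psi(z)\|\le\varrho\}\,dz .
\]

Take expectations, and condition on $\Psi(z)$ for each $z$. Each factor $e^{H(x)}$ acts as a tilt that shifts the conditional law of $J$ by $s\,x^\perp(x^\perp)^\top/n$. Under every such tilt we can thus write $T=V^{-1}+a\Id-\sqrt s\,W+E$. Here $W$ is GOE, and $E$ has rank at most $7$ and norm at most $n^C(1+\|W\|)$. Removing $E$ changes $|\det B|$ by at most a factor $(1+n\|E\|)^7$. By Cauchy--Schwarz and Lemma~\ref{lem:det}, the tilted expectation of $|\det B|$ is at most $n^Ce^{na^2/(2s)}$. In the remaining factors we may replace $\Psi(z)$ by $0$ at the cost of a factor $2$, because $\varrho$ is so small.

It remains to evaluate those factors. Under $\P_0$ we have $Jm\sim\mathcal N(0,\gamma\Id+s\,mm^\top/n)$. Its density at $z+am$ is
\[
2^{-1/2}\prod_i\sg_\gamma(z_i)\,\exp\Big\{n\Big[\frac{(S-aQ)^2}{4\gamma Q}-\frac{a^2}{2s}\Big]\Big\}.
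\]
Multiply by $e^{na^2/(2s)}$ and by $e^\Phi$ from \eqref{eq:phicond}, and substitute $S-aQ=2Q\beta_0+\gamma Q$. The result is $2^{-1/2}\fw(z)$.
\end{proof}

\subsection{Conditional moments of the partition function}

Under $\E^z$ we have $H(x)=\rho\ip xz+nw(aQ-S)/2+H(x^\perp)$, and $\|x^\perp\|^2=n(1-wQ)$. Hence
\begin{equation}\label{eq:R}
\begin{aligned}
R(x)&:=\E^z\big[2^{-n}e^{H(x)-ns/4-\Phi(m)}\big]\\
&=2^{-n}\exp\Big\{\rho\ip xz-\sum_i\log\cosh z_i-\frac{n(w-1)S}2+\frac{n\gamma Q(w-1)^2}4\Big\}.
\end{aligned}
\end{equation}
The corresponding expectation for a pair is $R(x)R(x')\exp\{s\ip{x^\perp}{x'^\perp}^2/(2n)\}$. Let $Z^+_{\rm in}$ and $Z^+_{\rm out}$ be the parts of $Z$ with $|w-1|\le2\eta$ and $|w-1|\ge\eta/2$, respectively.

For $\beta<1$ the map $z\mapsto z-\beta\tanh z$ is an increasing bijection of $\mathbb R$. Therefore
\[
p_{\gamma,\beta,w}(z)=(1-\beta v)\,\sg_\gamma(z-\beta m)\cosh\big(\sqrt w(z-\beta m)\big)e^{-w\gamma/2}
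\]
is a probability density. Put $\beta_w=\gamma(1-w)/2$, $\omega(y)=-y-\log(1-y)$, and
\begin{equation}\label{eq:e}
\fe(\beta)=\frac{\beta^2}{2s}-\overline{\omega(\beta v)}\ \ge\ \frac{\kappa\beta^2}2-\frac{\beta_+^3}{3(1-\beta_+)} .
\end{equation}

\begin{lem}\label{lem:first}
\textup{(a)} $\int_\cA\fw(z)\,dz\le n^C$.

\textup{(b)} If $\eps\le\eps_0$, then $\int_\cA\fw(z)\,\E^z[Z^+_{\rm out}e^{-\Phi}]\,dz\le n^Ce^{-r}$.
\end{lem}
\begin{proof}
(a) Take $\beta=\beta_0$. Convexity gives $\log\cosh(z-\beta m)-\log\cosh z\ge-\beta m^2$. Therefore
\[
\frac1n\sum_i\log\frac{p_{\gamma,\beta,1}(z_i)}{p_\gamma(z_i)}\ge-\beta(1-Q)-\overline{\omega(\beta v)}+\frac{\beta S}\gamma-\frac{\beta^2}{2s}-\beta Q=\frac{\beta^2}s+\fe(\beta).
\]
On $\cA$ we have $|\beta_0|\ll\kappa$, so $\fe(\beta_0)\ge0$. Thus $\fw(z)\le\prod_ip_{\gamma,\beta_0,1}(z_i)$. Round $\gamma$ and $\beta_0$, and integrate.

(b) Take $\beta=\beta_0+\beta_w$. Substituting $S=\gamma+2Q\beta_0$ and $1-w=2\beta_w/\gamma$ in \eqref{eq:R} gives
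\[
\fw(z)R(x)=2^{-n}e^{n\beta^2/s}\prod_i\sg_\gamma(z_i-\rho\gamma x_i).
\]
Since $\ip xm=n\rho Q$ and $S-\gamma(1-Q)-w\gamma Q=2Q\beta$, this equals
\[
2^{-n}e^{-n\fe(\beta)}\prod_i(1-\beta v_i)\,\sg_\gamma(z_i-\beta m_i-\rho\gamma x_i).
\]
After rounding $\gamma,\beta,\rho$, the product integrates to one for each $x$. For $\eps_0$ and $\eta_0$ small, on $\cA$ we have $\gamma\le0.1$, $\kappa\ge0.89\gamma$ and $\beta\le0.51\gamma$. So \eqref{eq:e} gives $\fe(\beta)\ge\gamma\beta^2/4$. If $|w-1|\ge\eta/2$, then $|\beta|\ge\gamma\eta/4-C\delta\eps\ge\gamma\eta/8$. Hence $n\fe(\beta)\ge cn\eps^3\eta^2\ge r$.
\end{proof}

For the second moment, define
\[
G_w(z)=\log\cosh\big(\sqrt w(z-\beta_wm)\big)-\log\cosh z-\frac{w-1}2zm-\frac{\gamma(w^2-1)}4m^2 .
\]
Let $\pi_\rho$ be the product measure on the cube with fields $\rho(z_i-\beta_wm_i)$. Direct substitution, using $\ip xm=n\rho Q$ in the first identity, gives
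\begin{align}
R(x)&=\pi_\rho(x)\exp\Big\{\sum_iG_w(z_i)\Big\}\qquad\text{for }\rho=\rho(x),\label{eq:G1}\\
G_w(z)&=\log\frac{p_{\gamma,\beta_w,w}(z)}{p_\gamma(z)}-\frac{\beta_w^2m^2}{2\gamma}+\omega(\beta_wv)\qquad\text{for }\beta_w<1.\label{eq:G2}
\end{align}
For $|w-1|\le2\eta$ we have $|\beta_w|\le\gamma\eta\le\vartheta(\gamma)/4$. Jensen's inequality in \eqref{eq:G2}, followed by \eqref{eq:scalar}, then gives an absolute $c_1>0$ with
\begin{equation}\label{eq:Gmean}
\E_\gamma G_w\le-\tfrac12\beta_w^2\vartheta(\gamma)+|\beta_w|^3\le-2c_1\eps^3(w-1)^2 .
\end{equation}
Set
\[
U(z)=\max_{|w-1|\le2\eta}\Big\{\sum_iG_w(z_i)+c_1n\eps^3(w-1)^2\Big\}.
\]

\begin{lem}\label{lem:second}
\textup{(a)} $\int_{\cA\cap\{U>1\}}\fw(z)\,dz\le n^Ce^{-r}$.

\textup{(b)} If $z\in\cA$ and $U(z)\le3$, then $\E^z[(Z^+_{\rm in})^2e^{-2\Phi}]\le n^C$.
\end{lem}
\begin{proof}
(a) The function $\ell(y)=\log\cosh\sqrt y$ satisfies $0<\ell'\le\frac12$ and $-\frac16\le\ell''\le0$, by the product formula for $\cosh$. Put $y_w=w(z-\beta_wm)^2$, and let dots denote derivatives in $w$. Then $G_1=\dot G_1=0$ and
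\[
\ddot G_w=\ell''(y_w)\dot y_w^2+\ell'(y_w)\ddot y_w-\gamma m^2/2,\qquad|\dot y_w|\le Csz^2,\qquad|\ddot y_w|\le Cs\gamma z^2 .
\]
Under $p_\gamma$, the variable $\xi=z^2/(s^2\eps)$ has bounded subexponential norm. The display shows that $g=G_w/(Cs^6\eps^2(w-1)^2)$ satisfies $g\le\xi$ and $|g|\le\xi+\xi^2$. Hence $\E_\gamma e^{tg}\le\exp(t\E_\gamma g+Ct^2)$ for $0\le t\le c$. By \eqref{eq:Gmean} and Chernoff's bound, for fixed $\gamma$ and $w$,
\[
p_\gamma^{\otimes n}\Big(\sum_iG_w(z_i)>-c_1n\eps^3(w-1)^2\Big)\le\exp(-cn\eps^2/s^{12}).
\]
On $\cA$ the additional factor in $\fw$ is at most $\exp(Cn\delta^2\eps^2)$, and $\delta^2=\eta_0^8s^{-24}$. Rounding $\gamma$ and $w$ proves (a).

(b) By symmetry we may restrict to $\rho(x),\rho(x')>0$. Round these to $\rho,\rho'$, and put $w=\rho^2$, $w'=\rho'^2$ and $y=x'-\rho'm$. By \eqref{eq:G1}, the pairs with these values contribute at most
\begin{equation}\label{eq:pair}
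Ce^{-c_1n\eps^3[(w-1)^2+(w'-1)^2]}\ \E\Big[\exp\Big\{\frac s{2n}\ip{x-\rho m}y^2\Big\};\ \|y\|^2\le n(1-w'Q)+1\Big].
\end{equation}
Here $x\sim\pi_\rho$ and $x'\sim\pi_{\rho'}$ are independent.

Let $u$ be the mean of $\pi_\rho$, put $d=u-\rho m$, and define $d'$ likewise. We have $|\tanh(\rho z)-\rho m|\le C|w-1||m|^3$ and $|u-\tanh(\rho z)|\le C\gamma|w-1||m|$ coordinatewise. So \eqref{eq:A} gives
\begin{equation}\label{eq:d}
\|d\|^2\le Cns^2\eps^2(w-1)^2,
\end{equation}
and similarly for $d'$.

By concavity of $\ell$, a sign with mean $u_i$ is sub-Gaussian with variance proxy $u_i/\operatorname{arctanh}u_i\le1-u_i^2/3$; this is the Kearns--Saul inequality \cite{KS98}. Thus, given $x'$, the variable $\ip{x-\rho m}y$ has mean $\ip dy$ and variance proxy $\Sigma=\sum_i(1-u_i^2/3)y_i^2$. We claim that $s\Sigma\le n(1-2c_2\eps)$ for some $c_2>0$ on the event in \eqref{eq:pair}.

First, $s\|y\|^2/n\le s(1-q)+Cs\eta\eps$, which suffices when $\eps\ge\eps_0$. Suppose $\eps<\eps_0$. Whenever $|m_i|\le\frac12$ we have $|u_i|\ge|m_i|/2$ and $|y_i|\ge\frac14$. Hence $\overline{u^2y^2}\ge c(Q-4\overline{m^4})\ge c\eps$. Together with $s(1-q)<1$, this proves the claim.

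Next, $\ip dy$ has mean $\ip d{d'}$ and variance proxy $\|d\|^2\le c_2n\eps/s$. So on the event in \eqref{eq:pair}, for every real $t$,
\[
\E\big[e^{t\ip{x-\rho m}y};\ \|y\|^2\le n(1-w'Q)+1\big]\le\exp\Big\{t\ip d{d'}+\frac{t^2n(1-c_2\eps)}{2s}\Big\}.
\]
Take $t=\sqrt{s/n}\,G$ and average over $G$. By \eqref{eq:d}, the expectation in \eqref{eq:pair} is at most
\[
(c_2\eps)^{-1/2}\exp\Big\{\frac{s\ip d{d'}^2}{2c_2n\eps}\Big\}\le(c_2\eps)^{-1/2}\exp\big\{Cs^5\eta^2\,n\eps^3(w-1)^2\big\}.
\]
Since $Cs^5\eta^2\le c_1$, the prefactor in \eqref{eq:pair} absorbs the exponential.
\end{proof}

\subsection{A gap in the deficits}\label{ss:gap}

\begin{prop}\label{prop:gap}
Let $n\eps^3\ge\log n$, $s\le2(\log n)^2$ and $L\ge0$. Outside an event of $\P$-probability $n^C(e^{-L}+e^{-r/2})$, $\Omega$ holds and every $m$ with $q/2\le Q\le2q$ and $\Def(m)\le r/2$ has the following properties.
\begin{enumerate}
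\item[(i)] It is typical. In particular, $|Q-q|\le q/4$.
\item[(ii)] If it is nearly stationary, then $\Def(m)<L$.
\end{enumerate}
\end{prop}
\begin{proof}
We work on $\Omega$ and use $\P(E)=\E_0[Z\mathbf 1_E]$. If $\Def(m)\le r/2$, then $Z\le e^{r/2}e^{\Phi(m)}$. So (i) follows from Lemma~\ref{lem:slepian}(b).

Suppose now that $m$ is typical and nearly stationary, with $L\le\Def(m)\le r/2$. There are three cases. In each we use Lemma~\ref{lem:KR}; the enlarged sets in $Z^+_{\rm in}$, $Z^+_{\rm out}$ and the slack in the bounds on $U$ account for the infimum in $f_*$.

\textbf{Case 1: $U(z)>2$.} Use $Z\le e^{r/2}e^\Phi$ and take $f=e^\Phi\mathbf 1\{U>1\}$. By Lemma~\ref{lem:second}(a), this case has probability at most $n^Ce^{-r/2}$.

\textbf{Case 2: $Z_{\rm out}\ge Z/2$.} If $\eps\ge\eps_0$, apply Lemma~\ref{lem:band}. Otherwise use $Z\le2Z_{\rm out}$, take $f=Z^+_{\rm out}$, and apply Lemma~\ref{lem:first}(b). The probability is at most $n^Ce^{-r}$.

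\textbf{Case 3: $U(z)\le2$ and $Z_{\rm in}\ge Z/2$.} Then $Z\le4Z_{\rm in}^2/Z\le4e^{-L}Z_{\rm in}^2e^{-\Phi}$. Take $f=(Z^+_{\rm in})^2e^{-\Phi}\mathbf 1\{U\le3\}$. By Lemmas~\ref{lem:second}(b) and~\ref{lem:first}(a), the probability is at most $n^Ce^{-L}$.
\end{proof}

\subsection{Leaving the critical window}

To start the tracking we need a point whose deficit is a small multiple of $n\eps^3$. We bound $\log Z$ from above and then construct a point of matching value.

\begin{lem}\label{lem:upper}
For every $\zeta>0$ there is $c_\zeta>0$ such that, for all $1<s\le2$,
\[
\P\big(\log Z>n\varphi(q)+\zeta n\eps^3\big)\le(n+1)e^{-c_\zeta n\eps^3}.
\]
\end{lem}
\begin{proof}
Let $Z_M$ be the part of $Z$ with $\ip\theta x=nM$. By symmetry take $M\ge0$. Put $\gamma=sM$, and let $t>0$ be small. Kahane's inequality \cite{Kah85} says that the expectation of a concave function of $\sum_xa_xe^{X_x-\E X_x^2/2}$, with $a_x\ge0$ and $X$ centered Gaussian, does not decrease when all covariances of $X$ decrease. Apply it to $y\mapsto y^t$ and the two processes in \eqref{eq:cov}, with $Q=M$. Then insert the factor $e^{\gamma(\ip\theta x-nM)}=1$ and sum over all $x$. This gives
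\[
e^{-t(1-t)nsM^2/4}\,\E Z_M^t\le e^{-tnsM^2/2-tn\gamma/2}\big(\E_\gamma\cosh^tz\big)^n .
\]
Under $p_\gamma$, $\log\cosh z$ has variance $\gamma^2/2+O(\gamma^3)$ and subexponential norm $O(\gamma)$. Hence
\[
\frac1{nt}\log\E Z_M^t\le\varphi(M)+\frac{t(s^2-s)M^2}4+CtM^3\le\varphi(M)+Ct(\eps^3+M^3).
\]
Since $F(\gamma)\le\gamma-c\gamma^2$ on $[0,2]$, we have $\varphi(M)\le C\eps^3-cM^3$. So the last bound is at most $(1-C't)\varphi(M)+C't\eps^3\cdot C\le\varphi(q)+C''t\eps^3$. Now use $Z^t\le\sum_MZ_M^t$ and Markov's inequality, with $t$ a small multiple of $\zeta$.
\end{proof}

\begin{lem}\label{lem:init}
For every $\zeta\in(0,1/2)$ there are $c_\zeta>0$ and a polynomial-time map $J\mapsto m$ with the following property. Let $A\ge1$ be fixed, and let $n\eps^3=(A+o(1))\log n$. Outside $\P$-probability $n^2e^{-c_\zeta n\eps^3}$,
\[
\|m\|_\infty=o(1),\qquad Q=(1+o(1))q,\qquad\Phi(m)\ge(1/12-\zeta)n\eps^3 .
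\]
\end{lem}
\begin{proof}
Let $E$ be the top eigenvalue of $J$, and let $u$ be a corresponding eigenvector with $\|u\|^2=n\eps$. Let $h$ be the projection of the coordinatewise cube $u^3/3$ onto $u^\perp$. Put $\tau=(\zeta/2)^2$, and define
\[
d=-\big((2+\tau)\Id-J\big)^{-1}h,\qquad m=u+d .
\]

Under $\P_0$ the direction of $u$ is uniform. Given $u$ and the eigenvalues, $J$ is rotationally invariant on $u^\perp$. By concentration on the sphere and the semicircle law, the following hold outside probability $n^{-\omega(1)}$:
\begin{gather*}
\|J\|\le2+\tau/2,\qquad\|u\|_\infty\le\sqrt\eps\log n,\qquad\overline{u^4}=3\eps^2+o(\eps^3),\qquad\overline{u^6}=(15+o(1))\eps^3,\\
\|h\|^2=(2/3+o(1))n\eps^3,\qquad-\ip hd\ge(1-\sqrt\tau-o(1))\|h\|^2,\qquad\|d\|_\infty=o(1).
\end{gather*}
For the last two, note that the semicircle Stieltjes transform at $2+\tau$ is at least $1-\sqrt\tau$. Also, $d$ is a bounded multiple of $h$ plus an isotropic vector of norm $O(\sqrt{\log n})$. These statements transfer to $\P$, because $\P(E')\le\P(Z>n^A)+n^A\P_0(E')$ for every event $E'$, and Lemma~\ref{lem:upper} bounds the first term.

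We next bound $E$ under $\P$. Householder reduction starting from $\theta$ \cite{Tro84} turns $J/\lambda$ into $\lambda e_1e_1^\top$ plus a tridiagonal matrix. Its independent entries are $\mathcal N(0,2/n)$ on the diagonal and $\chi_{n-j}/\sqrt n$ next to it. Test it on the vector $y_j=\sqrt{1-1/s}\,\lambda^{1-j}$, which has norm at most one. Since $\E\chi_{n-j}/\sqrt n\ge1-(j+1)/n$, the quadratic form has mean at least $\lambda+1/\lambda-C/(n\eps)$. It is sub-Gaussian with variance proxy $C\sum_jy_j^4/n\le C\eps/n$. Hence $E\ge1+s-\zeta\eps^2$ outside probability $\exp(-c\zeta^2n\eps^3)$.

Now expand, using $I(y)=y^2/2+y^4/12+y^6/30+O(y^8)$ and $d\perp u$:
\begin{align*}
\Phi(u)&=n\big[(E-1-s)\eps/2-\eps^3/4+o(\eps^3)\big],\\
\Phi(m)-\Phi(u)&=-\ip hd-\tfrac12\ip d{(2\Id-J)d}+o(n\eps^3)\ \ge\ -\tfrac12\ip hd-o(n\eps^3).
\end{align*}
The sum is at least $n\eps^3(-\zeta/2-1/4+(1-\sqrt\tau)/3-o(1))$, which proves the lemma.
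\end{proof}

\section{Completion of the proof}\label{s:complete}

\begin{proof}[Proof of Proposition~\ref{prop:track}]
There are at most $n^4$ grid points. Put $L=(D+C+5)\log n$, with $C$ from Proposition~\ref{prop:gap}, and fix $\zeta=\eta_0^{10}/10$. At grid points $s_-\le s\le2$ we have $r\ge2^{-30}\eta_0^{10}A\log n$. For $2\le s\le s_+$ we have $r\ge\sqrt n$. Choose $A$ so large that $r/2\ge L+1$ at all these points and $c_\zeta A\ge D+10$.

Outside probability $n^{-D}/2$, the following then hold. Proposition~\ref{prop:gap} applies at every grid point in $[s_-,s_+]$. Lemmas~\ref{lem:upper} and~\ref{lem:init} apply at $s_-$. The event $\Omega$ holds at every grid point. Consecutive matrices $J_s$ differ by at most $4n^{-3/2}$ in operator norm, so the deficit of any fixed $m$ changes by at most one between consecutive grid points.

At $s_-$ the starting point has $q/2\le Q\le2q$ and deficit at most $(2\zeta+o(1))n\eps^3\le r/2$. Suppose that an ascent at some grid point starts with these two properties. By Lemma~\ref{lem:ascent} the deficit never increases, and each step changes $Q$ by $o(q)$. So Proposition~\ref{prop:gap}(i), applied step by step, keeps $|Q-q|\le q/4$. The ascent ends at a nearly stationary point, whose deficit is less than $L$ by Proposition~\ref{prop:gap}(ii).

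At the next grid point the deficit is at most $L+1\le r/2$. By \eqref{eq:scalar}, $q$ changes by $O(n^{-3})$, so $Q$ still lies in $[q/2,2q]$. By induction, $\Def(m_s)<L$ at all grid points in $[s_-,s_+]$.

For $s<s_-$ the deficit of $m_s=0$ is $\log Z(J_s)$. We have $Z(J_{s_-})\le n^A$ on the event above. Since $\E_0Z=1$,
\[
\P\big(Z(J_s)>n^{A+D+5},\ Z(J_{s_-})\le n^A\big)\le n^A\,\P_0\big(Z(J_s)>n^{A+D+5}\big)\le n^{-D-5}.
\]
A union bound finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tap}]
Simulate the Brownian bridge and take $\widehat m=m_{\lambda^2}$. The running time is polynomial by Lemma~\ref{lem:ascent}, and the first inequality is Proposition~\ref{prop:track}. For the last inequality, Lemma~\ref{lem:slepian}(a) gives
\[
\P\big(\Omega,\ \max e^\Phi>KZ\big)\le K^{-1}\E_0[\mathbf 1_\Omega\max e^\Phi]\le n^C/K .
\]
Take $K=n^{C+D+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
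Suppose $\lambda\ge\log n$. Return $\widehat\theta(J)$ multiplied by a fair sign, and $\widetilde Z=Z\mu_J(\{\pm\widehat\theta\})=2^{1-n}e^{H(\widehat\theta)-ns/4}$. Both errors equal $1-\mu_J(\{\pm\widehat\theta\})$, whose expectation is $n^{-\omega(1)}$ by Lemma~\ref{lem:exact}.

Suppose $\lambda<\log n$. Run Algorithm~1 with the weights from Algorithm~2 and $\alpha=n^{-D-1}$. Lemma~\ref{lem:slepian}(a) gives $\E_0\hZ_k\le n^C$ for $k<N$, and $\E_0\hZ_N\le1$. Proposition~\ref{prop:track}, with $3D+4$ in place of $D$, and Lemma~\ref{lem:exact} give $\P(\cG^c)\le\alpha^3$ for some $K=n^{C(D)}$. So Lemma~\ref{lem:split} gives both error bounds. The number of particles is capped by a polynomial, and each requires at most one initialization and one ascent. None of the constants depends on $\lambda$.
\end{proof}

\appendix
\section{The determinant bound}

The identity \eqref{eq:dual} below is a known duality for characteristic polynomials of real symmetric matrices; see \cite{BH01}. We include its short derivation.

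\begin{lem}\label{lem:det}
Let $s\ge1$, $a\in\mathbb R$, and $V=\operatorname{diag}(v)$ with $v_i>0$ and $s\overline{v^2}\le1-1/n$. Then
\[
\E\big|\det\big((V^{-1}+(a+\mathrm i/n)\Id-\sqrt s\,W)V\big)\big|^2\le Cn^3e^{na^2/s}.
\]
\end{lem}
\begin{proof}
Put $\sigma^2=s/n$. Let $g,g'$ be standard Gaussians and let $\Gamma$ be $\mathrm{Gamma}(2,1)$, all independent. For complex vectors $b,b'$,
\begin{equation}\label{eq:dual}
\E\det(\operatorname{diag}b-\sqrt sW)\det(\operatorname{diag}b'-\sqrt sW)=\E\prod_i\big[(b_i+\mathrm i\sigma g)(b_i'+\mathrm i\sigma g')+\sigma^2\Gamma\big].
\end{equation}
To see this, write the two determinants as Berezin integrals in the variables $\bar\psi,\psi$ and $\bar\chi,\chi$. Averaging over $W$ produces the factor
\[
\exp\Big\{-\sigma^2\Big[\tfrac12(\bar\psi\cdot\psi)^2+\tfrac12(\bar\chi\cdot\chi)^2+(\bar\psi\cdot\chi)(\bar\chi\cdot\psi)+(\bar\psi\cdot\bar\chi)(\psi\cdot\chi)\Big]\Big\}.
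\]
Linearize the four terms with $g$, $g'$ and two standard complex Gaussians $\xi_1,\xi_2$. The sites decouple, and site $i$ integrates to the bracket in \eqref{eq:dual} with $\Gamma=|\xi_1|^2+|\xi_2|^2$.

Take $b_i=1/v_i+a+\mathrm i/n$ and $b_i'=\overline{b_i}$, its complex conjugate. Shift the contours of $g$ and $g'$ by $\mathrm ia/\sigma$. This removes $a$ and multiplies the modulus of the Gaussian density by $e^{a^2/\sigma^2}=e^{na^2/s}$. After multiplication by $v_i^2$, the $i$th factor is $\det(\Id_2+\mathrm i\sigma v_i\Sigma)$, where
\[
\Sigma=\begin{pmatrix}g+t&\sqrt\Gamma\\\sqrt\Gamma&g'-t\end{pmatrix},\qquad t=\frac1{n\sigma}\le n^{-1/2}.
\]
Since $\Sigma$ is real symmetric, this factor has modulus at most $\exp(\sigma^2v_i^2\|\Sigma\|_F^2/2)$. Finally,
\[
\E\exp\big\{(1-1/n)\|\Sigma\|_F^2/2\big\}\le n^3e^{nt^2}\le en^3 .\qedhere
\]
\end{proof}

\begin{thebibliography}{DHMR26}
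\bibitem[AV94]{AV94} D. Aldous and U. Vazirani. ``Go with the winners'' algorithms. FOCS, 1994.
\bibitem[BH01]{BH01} E. Br\'ezin and S. Hikami. Characteristic polynomials of real symmetric random matrices. \emph{Comm. Math. Phys.}, 2001.
\bibitem[BM80]{BM80} A. J. Bray and M. A. Moore. Metastable states in spin glasses. \emph{J. Phys. C}, 1980.
\bibitem[Bol19]{Bol19} E. Bolthausen. A Morita type proof of the replica-symmetric formula for SK. In \emph{Statistical Mechanics of Classical and Disordered Systems}, Springer, 2019.
\bibitem[BY22]{BY22} C. Brennecke and H.-T. Yau. The replica symmetric formula for the SK model revisited. \emph{J. Math. Phys.}, 2022.
\bibitem[Cel24]{Cel24} M. Celentano. Sudakov--Fernique post-AMP, and a new proof of the local convexity of the TAP free energy. \emph{Ann. Probab.}, 2024.
\bibitem[CFM23]{CFM23} M. Celentano, Z. Fan, and S. Mei. Local convexity of the TAP free energy and AMP convergence for $\mathbb Z_2$-synchronization. \emph{Ann. Statist.}, 2023.
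\bibitem[DAM17]{DAM17} Y. Deshpande, E. Abbe, and A. Montanari. Asymptotic mutual information for the balanced binary stochastic block model. \emph{Inf. Inference}, 2017.
\bibitem[DHMR26]{DHMR26} H. Du, B. Huang, S. Mohanty, and A. Rajaraman. Sampling from the Sherrington--Kirkpatrick model up to criticality. arXiv:2610.17717.
\bibitem[EKJ20]{EKJ20} A. El Alaoui, F. Krzakala, and M. I. Jordan. Fundamental limits of detection in the spiked Wigner model. \emph{Ann. Statist.}, 2020.
\bibitem[EMS22]{EMS22} A. El Alaoui, A. Montanari, and M. Sellke. Sampling from the Sherrington--Kirkpatrick Gibbs measure via algorithmic stochastic localization. FOCS, 2022.
\bibitem[FMM21]{FMM21} Z. Fan, S. Mei, and A. Montanari. TAP free energy, spin glasses and variational inference. \emph{Ann. Probab.}, 2021.
\bibitem[HLY26]{HLY26} Z. Hou, J. Liu, and Y. Yu. Simulated annealing and weak Poincar\'e inequalities with inverse-polynomial accuracy for the Sherrington--Kirkpatrick model. arXiv:2610.09882.
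\bibitem[HMP24]{HMP24} B. Huang, A. Montanari, and H. T. Pham. Sampling from spherical spin glasses in total variation via algorithmic stochastic localization. Preprint, 2024.
\bibitem[Kah85]{Kah85} J.-P. Kahane. Sur le chaos multiplicatif. \emph{Ann. Sci. Math. Qu\'ebec}, 1985.
\bibitem[KS98]{KS98} M. Kearns and L. Saul. Large deviation methods for approximate probabilistic inference. UAI, 1998.
\bibitem[Li26]{Li26} Z. Li. Efficient posterior sampling for $\mathbb Z_2$ synchronization. arXiv preprint, October 2026.
\bibitem[LSS26]{LSS26} H. Lee, J. S. Sandhu, and J. Shi. Potential Hessian ascent IV: Sampling the Sherrington--Kirkpatrick model at $\beta<1$. arXiv:2609.30590.
\bibitem[MW23]{MW23} A. Montanari and Y. Wu. Posterior sampling in high dimension via diffusion processes. Preprint, 2023.
\bibitem[OAI26a]{OAI26a} OpenAI. A spectral gap throughout the high-temperature Sherrington--Kirkpatrick phase. Preprint, 2026.
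\bibitem[OAI26b]{OAI26b} OpenAI. Critical mixing in the Sherrington--Kirkpatrick model. Preprint, 2026.
\bibitem[PS26]{PS26} V. Paliy and Y. Sohn. Rapid mixing within a phase for Ising models. arXiv:2610.23777.
\bibitem[RS26]{RS26} Sampling in the replica symmetric regime: From $\mathbb Z_2$ synchronization to Sherrington--Kirkpatrick model. arXiv:2610.08199.
\bibitem[SJ89]{SJ89} A. Sinclair and M. Jerrum. Approximate counting, uniform generation and rapidly mixing Markov chains. \emph{Inform. and Comput.}, 1989.
\bibitem[Tro84]{Tro84} H. F. Trotter. Eigenvalue distributions of large Hermitian matrices; Wigner's semi-circle law and a theorem of Kac, Murdock, and Szeg\H o. \emph{Adv. Math.}, 1984.
\end{thebibliography}

\end{document}
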